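# The Continuum Lasso and Wide Two-Layer Networks: Global Convergence in the Zero-Temperature Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Training a wide two-layer network with weight decay, locating spikes off a grid, and fitting a mixture by nonparametric maximum likelihood are all lasso problems over a continuum of predictors. They are commonly solved by moving many weighted particles along a gradient flow. Chizat and Bach proved in 2018 that, from a well-spread start, the limit of this flow is a global minimizer *provided that the limit exists*. Whether it exists was left open. We resolve the question for finitely many observations, with losses and differentiable dictionaries that are analytic, semialgebraic, or more generally tame. Our results parallel the analysis of the Deterministic Bayesian Lasso, in which the noise of a posterior sampler is switched off and the limiting dynamics are studied through subproblems. We show that (1) the flow always converges, (2) from every start with full support it reaches the global minimum with error $o(1/t)$, and (3) with $m$ random particles it converges to an exact global minimizer with probability at least $1-Ce^{-cm}$. No nondegeneracy condition or step-size ratio is needed. The main tool is a Łojasiewicz inequality on the space of measures. For almost all data, we also obtain global optimality for smooth dictionaries that are not tame, and convergence to the maximum margin once a classifier has separated the sample.

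## 1 Introduction

In many regression problems the predictors are indexed by a continuous parameter, such as the direction of a neuron, the location of a spike, or the mean of a mixture component. The coefficient vector of the lasso is then a measure, and the penalty is its total mass. The problem is convex but infinite-dimensional. In practice one represents the measure by particles and runs gradient descent on their weights and positions. Convexity is lost in this representation, and suboptimal local minimizers can exist however many particles are used.

The standard explanation for the success of this method is the theorem of Chizat and Bach (2018). It states that if the initial particles cover all directions, and *if the many-particle flow converges*, then its limit is globally optimal. The second hypothesis concerns the outcome of the very algorithm being analyzed. Versions of it recur in Rotskoff et al. (2019), Chizat and Bach (2020), Wojtowytsch (2020), Bach and Chizat (2022) and Yan et al. (2024). Unconditional guarantees are known when noise is added (Mei et al., 2018; Wei et al., 2019; Hu et al., 2021), or when the problem is nondegenerate and positions move sufficiently slowly relative to weights (Chizat, 2022). For the unmodified flow, the missing ingredient has been a Łojasiewicz inequality for objectives that are not geodesically convex.

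For a finite dictionary, Rajaratnam et al. (2016) answered an analogous question. They sent the variance $\sigma^2$ to zero in the Gibbs sampler of the Bayesian lasso and proved that the resulting recursion, the Deterministic Bayesian Lasso, solves the lasso without noise or smoothing. Their argument has four parts. The objective is monotone. Each fixed point solves the lasso on a subset of the $p$ predictors, so there are at most $2^p$ fixed points and the iterates must converge. A random start keeps all coefficients nonzero. Finally, near a wrong fixed point some small coefficient grows geometrically.

In this paper we treat a continuum of predictors. The particle flow is the $\sigma^2\to0$ limit of a posterior sampler, and the first, third and fourth parts have known counterparts. The second part fails, because there are now uncountably many subsets of predictors. We use a different reduction to subproblems. With $n$ observations, *every* measure can be replaced by one with $n+2$ atoms that has the same fit, the same objective value, and the same rate of descent. Inequalities for a single finite-dimensional function therefore hold on the whole space of measures, uniformly in the number of particles.

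This removes the convergence hypothesis, and it also gives exact optimality for finite networks. To our knowledge, neither conclusion was previously available in this generality. The results concern finitely many observations and differentiable, two-homogeneous parametrizations. They do not cover the plain ReLU or population risks with infinite-dimensional features, and the constants depend on the problem in a way that we do not quantify.

## 2 Methodology

### 2.1 The Continuum Lasso and Its Posterior

Let $\Theta$ be a compact $C^\infty$ submanifold of $\mathbb R^d$ without boundary, possibly disconnected. For functions on $\Theta$, the symbol $\nabla$ denotes the gradient along $\Theta$. A *dictionary* is a map $\phi:\Theta\to\mathbb R^n$. For a finite nonnegative Borel measure $\nu$ on $\Theta$, write $|\nu|=\nu(\Theta)$ and $h(\nu)=\int\phi\,d\nu$. The continuum lasso minimizes

$$F(\nu)=R\big(h(\nu)\big)+\lambda|\nu|. \tag{1}$$

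Signed coefficients are handled by two copies of the index set, carrying $\phi$ and $-\phi$. For finite $\Theta$ and $R(h)=\frac12\|y-h\|^2$, this is the ordinary lasso.

We impose the following conditions, together called **Assumption 1**. The dictionary is $C^1$ with Lipschitz derivative, and $\lambda>0$. The loss $R$ is convex, with locally Lipschitz gradient, on an open convex set $O\subseteq\mathbb R^n$. The domain $\mathcal D=\{\nu:h(\nu)\in O\}$ is nonempty, and each sublevel set $K_L=\{\nu\in\mathcal D:F(\nu)\le L\}$ is weakly compact. The last requirement is automatic if $O=\mathbb R^n$ and $R$ is bounded below. It implies that the minimum $F^\star$ is attained.

Our main results also require that $\Theta$, $\phi$ and $R$ be *tame*, that is, definable in a common o-minimal expansion of the real field (van den Dries, 1998). We call this **Assumption 2**. One such structure contains all semialgebraic functions, $\exp$, $\log$, and all analytic functions restricted to compact boxes, and is closed under composition (van den Dries and Miller, 1994). The squared, Huber and logistic losses are therefore tame, as is every analytic dictionary on a sphere or torus.

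The first variation of $F$ at $\nu$ is

$$V_\nu(\theta)=\lambda+\big\langle\nabla R(h(\nu)),\phi(\theta)\big\rangle .$$

To see the Bayesian interpretation, let $\Theta$ be the unit sphere and put $\Phi(w)=\|w\|^2\phi(w/\|w\|)$, with $\Phi(0)=0$. Vectors $w_1,\dots,w_m$ define the measure $\nu=m^{-1}\sum_j\|w_j\|^2\delta_{w_j/\|w_j\|}$, and (1) becomes

$$F_m(w)=R\Big(\frac1m\sum_{j=1}^m\Phi(w_j)\Big)+\frac\lambda m\sum_{j=1}^m\|w_j\|^2. \tag{2}$$

Thus $\exp(-mF_m/\sigma^2)$ is an unnormalized posterior under independent Gaussian priors. Its modes do not depend on $\sigma^2$, and it is invariant for the sampler $dw_j=-m\nabla_{w_j}F_m\,dt+\sqrt2\,\sigma\,dB_j$.

### 2.2 The Zero-Temperature Flow

At $\sigma^2=0$ the sampler becomes $\dot w_j=-m\nabla_{w_j}F_m$. In polar coordinates $w_j=r_j\theta_j$, this reads $\dot\theta_j=-\nabla V_\nu(\theta_j)$ and $\frac{d}{dt}r_j^2=-4V_\nu(\theta_j)r_j^2$. These equations make sense for any $\Theta$ and any initial measure.

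We also allow arbitrary speeds. Fix $\alpha>0$ and a Lipschitz function $\beta:\Theta\to[0,\infty)$ that can vanish only where $\phi$ vanishes. Usually $\beta$ is a positive constant; the extra freedom is used in Section 5.3. Given $\nu_0\in\mathcal D$, the *flow* is

$$\dot X_t=-\beta(X_t)\nabla V_t(X_t),\qquad \dot\omega_t=-\alpha V_t(X_t)\,\omega_t,\qquad \nu_t=(X_t)_\#(\omega_t\nu_0), \tag{3}$$

where $V_t=V_{\nu_t}$, $X_0(\theta)=\theta$ and $\omega_0(\theta)=1$. This is also known as the Wasserstein–Fisher–Rao gradient flow of $F$. An atomic $\nu_0$ gives the particle method itself.

The Deterministic Bayesian Lasso can be written as $b_j^{(k+1)}=|b_j^{(k)}|\,x_j^T(y-\mathbf Xb^{(k+1)})/\lambda$, where $\mathbf X$ is the design matrix with columns $x_j$. As in (3), a coefficient is amplified exactly when its optimality inequality is violated.

Define the *dissipation*

$$D(\nu)=\int\big(\alpha V_\nu^2+\beta\|\nabla V_\nu\|^2\big)\,d\nu .$$

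Both $F$ and $D$ are weakly continuous on $\mathcal D$.

**Lemma 1.** *Under Assumption 1, the following hold.*

*(i) The flow exists uniquely for all $t\ge0$. Each $X_t$ is a homeomorphism of $\Theta$, and each $\omega_t$ is continuous and positive.*

*(ii) For every $g\in C^1(\Theta)$,*

$$\frac d{dt}\int g\,d\nu_t=-\int\big(\alpha V_tg+\beta\langle\nabla V_t,\nabla g\rangle\big)d\nu_t,\qquad\text{and}\qquad\frac d{dt}F(\nu_t)=-D(\nu_t). \tag{4}$$

*(iii) For each $T$, the map $\nu_0\mapsto F(\nu_T)$ is weakly continuous on $\mathcal D$.*

*Parts (i) and (ii) remain true for $\lambda=0$, without compact sublevel sets, if $\nabla R$ is bounded and Lipschitz on $\mathbb R^n$.*

*Proof.* See Supplemental Section A. ∎

### 2.3 Alternative Representations and Fixed-Point Results

#### 2.3.1 Alternative Representation

Carathéodory's theorem is classically used to show that problems like (1) have sparse minimizers (Lindsay, 1983; Boyer et al., 2019). We apply it to arbitrary measures, and we include the dissipation among the quantities to be preserved. Put $N=n+2$.

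**Lemma 2.** *For every $\nu\in\mathcal D$ there is a measure $\tilde\nu=\sum_{j=1}^Nr_j^2\delta_{\theta_j}$ with the same values of $h$, $|\cdot|$, $F$ and $D$.*

*Proof.* We may assume $\nu\ne0$. The function $e=\alpha V_\nu^2+\beta\|\nabla V_\nu\|^2$ is continuous. Hence $|\nu|^{-1}\int(\phi,e)\,d\nu$ lies in the convex hull of the compact set $\{(\phi(\theta),e(\theta)):\theta\in\Theta\}\subset\mathbb R^{n+1}$, and is a convex combination of $n+2$ of its points. Multiplying the weights by $|\nu|$ gives a measure $\tilde\nu$ with the same mass, the same fit, and $\int e\,d\tilde\nu=D(\nu)$. Equal fits imply $V_{\tilde\nu}=V_\nu$, so this integral is $D(\tilde\nu)$. ∎

The reduced measures are parametrized by $x=(r_j,\theta_j)_{j\le N}\in(\mathbb R\times\Theta)^N$. Let $h(x)=\sum_jr_j^2\phi(\theta_j)$ and $G(x)=R(h(x))+\lambda\sum_jr_j^2$. Then

$$\partial_{r_j}G=2r_jV_{\tilde\nu}(\theta_j),\qquad\nabla_{\theta_j}G=r_j^2\,\nabla V_{\tilde\nu}(\theta_j). \tag{5}$$

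**Lemma 3.** *Under Assumption 1, for each $L$ there is a constant $C_L$ with the following property. If $\nu\in K_L$ and $x$ is supplied by Lemma 2, then $G(x)=F(\nu)$ and $\|\nabla G(x)\|^2\le C_LD(\nu)$.*

*Proof.* On $K_L$, the mass is bounded by some $B$, and $\nabla R(h(\nu))$, $V_\nu$ and $\nabla V_\nu$ are uniformly bounded. Choose $\varepsilon>0$ so that $V_\nu\ge\lambda/2$ wherever $\|\phi\|<\varepsilon$. On the compact set $\{\|\phi\|\ge\varepsilon\}$, the function $\beta$ has a positive lower bound. In both regions,

$$V_\nu^2+\|\nabla V_\nu\|^2\le C\big(\alpha V_\nu^2+\beta\|\nabla V_\nu\|^2\big)$$

with $C$ depending only on $L$. By (5) and $r_j^2\le B$, we have $\|\nabla G(x)\|^2\le(4+B)\,C\,D(\tilde\nu)$. ∎

#### 2.3.2 Fixed Points

We call $\nu$ a *fixed point* if $D(\nu)=0$. As for a finite dictionary, every fixed point solves a restricted problem.

**Lemma 4.** *A fixed point $\nu$ minimizes $F$ among measures carried by $\operatorname{supp}\nu$. If $V_\nu\ge0$ on $\Theta$, it is a global minimizer.*

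*Proof.* Since $D(\nu)=0$, the continuous function $V_\nu$ vanishes on $\operatorname{supp}\nu$. By convexity, for every $\nu'\in\mathcal D$,

$$F(\nu')\ge F(\nu)+\int V_\nu\,d(\nu'-\nu)=F(\nu)+\int V_\nu\,d\nu'. \tag{6}$$

Both claims follow. ∎

## 3 Convergence Analysis

Two lemmas precede the main theorem. The first takes the place of the finiteness of the set of fixed points. It relies on the following result.

**Kurdyka's inequality** (Kurdyka, 1998, Theorem 1). *Let $f$ be a positive, tame, $C^1$ function on a bounded open subset of Euclidean space. There exist $\rho>0$ and a continuous increasing function $\psi:[0,\rho)\to[0,\infty)$, tame and $C^1$ on $(0,\rho)$, with $\psi(0)=0$ and*

$$\psi'(f(x))\,\|\nabla f(x)\|\ge1\quad\text{whenever } f(x)<\rho .$$

We may take $\psi$ concave. Indeed, the tame function $\psi'$ is monotone near zero, and if it is nondecreasing there, then $\psi$ can be replaced by a linear function.

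To apply the inequality on $\Theta$, we compose functions with the nearest-point projection $\pi$ from a bounded tubular neighborhood of $\Theta$. This map is smooth and tame. At points of $\Theta$, the Euclidean gradient of $g\circ\pi$ equals $\nabla g$.

**Lemma 5.** *Under Assumptions 1 and 2, for all real $L$ and $c$ there exist $\rho>0$ and a concave $\psi$ as above such that*

$$\psi'\big(F(\nu)-c\big)\sqrt{D(\nu)}\ge1\qquad\text{for all }\nu\in K_L\text{ with }c<F(\nu)<c+\rho. \tag{7}$$

*Proof.* Let $B$ bound the mass on $K_L$, and extend $h(x)$ and $G(x)$ using $\pi$. Consider the points $x$ with every $\theta_j$ in the tubular neighborhood, $\sum_jr_j^2<B+1$, $h(x)\in O$ and $G(x)>c$. They form a bounded, open, tame set. Apply Kurdyka's inequality to $G-c$ on this set.

For $\nu$ as in (7), the point $x$ of Lemma 2 belongs to the set. Lemma 3 then gives $\psi'(F(\nu)-c)\sqrt{C_LD(\nu)}\ge1$. Multiply $\psi$ by $\sqrt{C_L}$. ∎

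The second lemma says that wrong fixed points repel. Its trapping argument is adapted from Chizat and Bach (2018). We allow the residuals to misbehave on a set of times of finite length, which will be needed in Section 4.

**Lemma 6.** *Consider a flow as in Lemma 1 with $\operatorname{supp}\nu_0=\Theta$. Suppose that $\Theta$ and $\phi$ are tame, or that $\phi$ is $C^\infty$. Suppose also that $u_t=\nabla R(h(\nu_t))$ is bounded, and that for some $u\in\mathbb R^n$ the set $\{t:\|u_t-u\|>\varepsilon\}$ has finite Lebesgue measure for every $\varepsilon>0$. Then, with $V=\lambda+\langle u,\phi\rangle$,*

$$\liminf_{t\to\infty}\frac{\log|\nu_t|}{t}\ge-\alpha\min_\Theta V .$$

*Proof.* See Supplemental Section A. ∎

We can now state the main result.

**Theorem 7.** *Under Assumptions 1 and 2, the following hold for every $\nu_0\in\mathcal D$.*

*(i) $\int_0^\infty\sqrt{D(\nu_t)}\,dt<\infty$, and $\nu_t$ converges weakly to a fixed point $\nu_\infty$.*

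*(ii) $F(\nu_t)-F(\nu_\infty)=o(1/t)$.*

*(iii) If $\operatorname{supp}\nu_0=\Theta$, then $\nu_\infty$ is a global minimizer of $F$.*

*Proof.* See Supplemental Section A. ∎

A finite set of particles does not have full support in a continuum. However, Lemma 5 holds for all numbers of particles at once, and so it separates $F^\star$ from every other fixed-point value. This turns approximate optimality into exact optimality.

**Theorem 8.** *Under Assumptions 1 and 2, the set $\mathcal G$ of initial measures whose flow converges to a global minimizer is weakly open.*

*In particular, let $\nu_0\in\mathcal D$ have full support. Let $(a_j,\theta_j)\in[0,\infty)\times\Theta$ be i.i.d., with $E[a_1g(\theta_1)]=\int g\,d\nu_0$ for all continuous $g$, and $Ee^{\tau a_1}<\infty$ for some $\tau>0$. Then there are $C,c>0$ such that, for all $m$,*

$$P\Big(\frac1m\sum_{j=1}^ma_j\delta_{\theta_j}\in\mathcal G\Big)\ge1-Ce^{-cm}.$$

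*Proof.* Apply Lemma 5 at the level $F^\star$ with $L=F^\star+1$. There is $\rho^\star\in(0,1)$ such that no fixed point has value in $(F^\star,F^\star+\rho^\star)$. By monotonicity and Theorem 7(i),

$$\mathcal G=\bigcup_{T\ge0}\{\nu_0\in\mathcal D:F(\nu_T)<F^\star+\rho^\star\}.$$

This set is open by Lemma 1(iii), and it contains every full-support $\nu_0$ by Theorem 7(iii).

It therefore contains a neighborhood of the given $\nu_0$ of the form $\{\nu:\max_{k\le K}|\int g_k\,d(\nu-\nu_0)|<\delta\}$, with $g_1,\dots,g_K$ continuous. For the random measure, each $\int g_k\,d\nu$ is an average of i.i.d. variables with an exponential moment. Chernoff's bound and a union bound finish the proof. ∎

*Remark.* The convergence need not be exponential. Let $\Theta$ be a point, $\phi=1$ and $R(h)=\frac12(h-\lambda)^2$. Then $\frac d{dt}|\nu_t|=-\alpha|\nu_t|^2$, and $F(\nu_t)-F^\star$ is of order $t^{-2}$.

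## 4 Properties of the Zero-Temperature Flow

### 4.1 Connections to Other Methods

#### 4.1.1 Mean-Field and Conic Particle Gradient Descent

Chizat and Bach (2018, Theorem 3.3) treat two-homogeneous models with values in a Hilbert space. They assume a Sard-type property and convergence of the flow in the Wasserstein distance $W_2$. For tame models with finitely many outputs, both are now consequences (see Corollary 12). Wojtowytsch (2020) characterizes convergence to minimal risk through convergence of the first variations, which still has to be verified.

Chizat (2022) proves exact global convergence of (3) when the minimizer is sparse and nondegenerate and $\beta/\alpha$ is below a problem-dependent threshold. Under those hypotheses he obtains an exponential rate. Theorems 7 and 8 need neither hypothesis. This matters for networks, since ordinary gradient flow fixes $\beta/\alpha=1/4$.

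At positive temperature, global convergence and rates come from the entropy term (Hu et al., 2021; Nitanda et al., 2022), which disappears at $\sigma^2=0$.

#### 4.1.2 Łojasiewicz Inequalities and Saddle Avoidance

The passage from (7) to finite length is Łojasiewicz's classical argument, in the form given by Kurdyka (1998). Applied directly to (2), it proves convergence at each fixed width, with constants that may depend on the width, and it says nothing about optimality. Blanchet and Bolte (2018) study Łojasiewicz inequalities for displacement convex functionals, a class that does not contain (1) in general. The new step here is Lemma 2.

Saddle-avoidance theorems (Lee et al., 2019; Muşat and Boumal, 2025) do not imply Theorem 8. Suppose that the atoms of a fixed point are local, but not global, minimizers of $V_\nu$. Split them among any number of nonzero neurons. By (6), the result is a local minimizer of $F_m$, however large $m$ is.

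### 4.2 Smooth Dictionaries That Are Not Tame

For squared loss, tameness can be exchanged for smoothness at the cost of a null set of responses.

**Theorem 9.** *Let $\phi$ be $C^\infty$, $\lambda>0$ and $R(h)=\frac12\|y-h\|^2$. For Lebesgue-almost every $y\in\mathbb R^n$, every flow with $\operatorname{supp}\nu_0=\Theta$ satisfies $F(\nu_t)\to F^\star$.*

*Proof.* Write $G_y$ for the function $G$ with response $y$. On the manifold of pairs $(x,x')$ with $h(x)\ne h(x')$, put $H(x,x',y)=G_y(x)-G_y(x')$. Since $\nabla_yH=h(x')-h(x)\ne0$, zero is a regular value of $H$. By the parametric transversality theorem (Guillemin and Pollack, 1974, Chapter 2), zero is also a regular value of $H(\cdot,\cdot,y)$ for almost every $y$.

Fix such a $y$. Two critical points of $G_y$ with equal values must then have equal fits. By Lemmas 2 and 3, the same is true of two fixed points of the flow.

Let $c=\lim F(\nu_t)$. By (4), $\int_0^\infty D(\nu_t)\,dt<\infty$, so there are times $t_k\to\infty$ with $D(\nu_{t_k})\to0$. Along *any* such sequence, every weak limit point is a fixed point of value $c$. All these limit points therefore have the same fit $h_\infty$.

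By compactness, for each $\varepsilon>0$ the dissipation is bounded away from zero at all large times with $\|h(\nu_t)-h_\infty\|>\varepsilon$. These times thus have finite measure, and Lemma 6 applies with $u=h_\infty-y$. Since the mass is bounded, $\lambda+\langle u,\phi\rangle\ge0$. Lemma 4 gives $c=F^\star$. ∎

### 4.3 A Similar Flow for Maximum-Margin Classification

Now let $\phi_i(\theta)$ be the output of unit $\theta$ on observation $i$, multiplied by its label $\pm1$. In this subsection we take $\lambda=0$, a constant $\beta>0$, and

$$R(h)=\log\sum_{i=1}^ne^{-h_i}.$$

We assume that $\Theta$ and $\phi$ are tame and that $\phi$ is $C^1$ with Lipschitz derivative. Up to a change of time, (3) is then unpenalized training with the exponential loss. The largest normalized margin is

$$\gamma^\star=\max_{|\nu|=1}\ \min_i h_i(\nu).$$

Chizat and Bach (2020) prove that the flow attains $\gamma^\star$ if both $\nu_t/|\nu_t|$ and $\nabla R(h(\nu_t))$ converge. We replace these hypotheses by two others. The data must be generic, and the exponential loss must fall below one at some time. The latter is the separation condition of Lyu and Li (2020) and Ji and Telgarsky (2020).

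Genericity refers to the scale of the observations. For $s\in(0,\infty)^n$, let $\phi^s=(s_1\phi_1,\dots,s_n\phi_n)$. A *stationary triple* for $\phi^s$ consists of a probability measure $\nu$, a probability vector $p$ and a number $\gamma>0$ such that

$$\langle p,\phi^s\rangle=\gamma\ \text{ and }\ \nabla\langle p,\phi^s\rangle=0\ \text{ on }\operatorname{supp}\nu,\qquad\int\phi_i^s\,d\nu\ge\gamma\ \text{ for all }i. \tag{8}$$

The next lemma is in the spirit of the genericity results of Drusvyatskiy et al. (2016).

**Lemma 10.** *Let $\mathcal N$ be the set of $s$ for which two stationary triples have the same $\gamma$ but different $p$. Then $\mathcal N$ is tame and Lebesgue-null.*

*Proof.* See Supplemental Section A. ∎

**Theorem 11.** *Let $s\notin\mathcal N$, and run the flow with dictionary $\phi^s$ from a measure of full support. If $\sum_ie^{-h_i(\nu_t)}<1$ at some time, then*

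$$\frac{\min_ih_i(\nu_t)}{|\nu_t|}\longrightarrow\gamma^\star ,$$

*where $h$ and $\gamma^\star$ are computed from $\phi^s$.*

*Proof.* See Supplemental Section A. ∎

## 5 Applications of the Zero-Temperature Flow

### 5.1 Two-Layer Networks with Weight Decay

Given inputs $z_1,\dots,z_n\in\mathbb R^q$, consider neurons with a fixed sign $\epsilon\in\{-1,1\}$, a trainable vector $w\in\mathbb R^q$, and outputs

$$\Phi_i(\epsilon,w)=\epsilon\,\|w\|^2\chi\big(\langle w,z_i\rangle/\|w\|\big).$$

The activation $\chi$ is assumed to have a Lipschitz derivative and to be tame on bounded intervals. The squared ReLU gives the neuron $\epsilon\max(0,\langle w,z_i\rangle)^2$. The hyperbolic tangent, softplus and GELU are also admissible in this parametrization. Let $R$ be tame, convex and bounded below on $\mathbb R^n$, with locally Lipschitz gradient.

An infinitely wide network is a probability distribution $\mu$ of $(\epsilon,w)$, with objective $R(\int\Phi\,d\mu)+\lambda\int\|w\|^2d\mu$. Suppose that $\mu_0$ has a finite second moment and charges every nonempty open cone of $w$, for both signs.

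**Corollary 12.** *For every data set and every $\lambda>0$, the mean-field gradient flow $\mu_t$ converges in $W_2$ to a global minimizer, with objective error $o(1/t)$. If $m$ neurons are initialized independently, with uniform signs and centered isotropic Gaussian weights, then gradient flow on (2) converges to a global minimizer of the infinite-width objective with probability at least $1-Ce^{-cm}$.*

*Proof.* Take $\Theta=\{-1,1\}\times S^{q-1}$. Let $\nu_t$ be the image of $\|w\|^2\mu_t$ under $(\epsilon,w)\mapsto(\epsilon,w/\|w\|)$. By Section 2.2, $\nu_t$ follows (3) with $\alpha=4$ and $\beta=1$, and $\nu_0$ has full support. Moreover,

$$\int\|\dot w_t\|^2\,d\mu_0=\int\big(4V_t^2+\|\nabla V_t\|^2\big)d\nu_t=D(\nu_t).$$

By Theorem 7(i), $w_t$ converges in $L^2(\mu_0)$, and hence $\mu_t$ converges in $W_2$. The same reasoning gives convergence of the weights when $\mu_0$ is an empirical measure. The remaining claims follow from Theorems 7 and 8, with $a_j=\|w_j(0)\|^2$. ∎

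*Remark.* For the squared ReLU, rescaling $z_i$ rescales $\phi_i$ by a positive factor. With the labels fixed, the inputs for which the uniqueness property of Lemma 10 fails form a semialgebraic set. This set is null by Lemma 10 and Fubini's theorem in polar coordinates. Theorem 11 therefore applies to almost every $(z_1,\dots,z_n)$.

### 5.2 Spike Deconvolution

Let $\Theta$ consist of two copies of a torus. Let $\pm\phi(\theta)$ list finitely many Fourier coefficients, or finitely many samples, of an analytic point-spread function centered at $\theta$. With squared loss, (1) is the Beurling lasso, and Assumptions 1 and 2 hold. Theorems 7 and 8 show that the particle flow solves it for all constants $\alpha,\beta>0$. The spikes need not be separated, and the solution need not be unique.

### 5.3 Nonparametric Maximum Likelihood for Gaussian Mixtures

Given $z_1,\dots,z_n\in\mathbb R^q$, let $\phi_i(\xi)=\exp(-\|\xi-z_i\|^2/2)$ and $R(h)=-n^{-1}\sum_i\log h_i$ on $O=(0,\infty)^n$. With $\lambda=\alpha=1$ and Euclidean gradients, (3) is the flow of Yan et al. (2024). Their optimality guarantee assumes that a limit exists.

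**Corollary 13.** *From every probability measure with full support on $\mathbb R^q$, this flow converges weakly to a nonparametric maximum likelihood estimator of the mixing distribution.*

*Proof.* Identify $\mathbb R^q$ with the sphere $\Theta=S^q$ minus its north pole by stereographic projection. The dictionary extends smoothly by zero at the pole, and it is tame. Euclidean gradient flow becomes (3) with $\beta=4(1+\|\xi\|^2)^{-2}=(1-\theta_{q+1})^2$, which vanishes only at the pole.

Since $h_i(\nu)\le|\nu|$, we have $F(\nu)\ge|\nu|-\log|\nu|$. On each sublevel set the mass is therefore bounded, and then each $h_i$ is bounded away from zero. Thus Assumptions 1 and 2 hold.

By (4), $\frac d{dt}|\nu_t|=1-|\nu_t|$, so the mass stays equal to one. By Theorem 7, $\nu_t$ converges on the sphere to a global minimizer. The limit has no mass at the pole, where the first variation equals one. Hence the convergence also holds weakly on $\mathbb R^q$. On probability measures, minimizing $F$ is the same as maximizing the likelihood. ∎

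## 6 Conclusion

Removing the noise from a posterior sampler leaves a globally convergent method for the lasso, even over a continuum of predictors. For tame problems with finitely many observations, the convergence hypothesis of the mean-field theory can be dropped, and sufficiently many random particles reach the exact optimum with high probability. Both facts follow from comparing every measure with a subproblem on $n+2$ predictors.

Several questions remain open. The reduction does not apply to infinite-dimensional features or to parametrizations that are only one-homogeneous. Nor does it control unpenalized regression when the mass diverges. For the plain ReLU the particle flow need not be a homeomorphism, and Boursier and Flammarion (2025) give unpenalized examples in which arbitrarily wide networks fail. Finally, we have no explicit bound on the width or the time needed to pass below $F^\star+\rho^\star$.

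## References

Bach, F. and Chizat, L. (2022). Gradient descent on infinitely wide neural networks: global convergence and generalization. *Proc. International Congress of Mathematicians*.

Blanchet, A. and Bolte, J. (2018). A family of functional inequalities: Łojasiewicz inequalities and displacement convex functions. *J. Funct. Anal.* **275**.

Boursier, E. and Flammarion, N. (2025). Early alignment in two-layer networks training is a two-edged sword. *J. Mach. Learn. Res.* **26**.

Boyer, C., Chambolle, A., De Castro, Y., Duval, V., de Gournay, F. and Weiss, P. (2019). On representer theorems and convex regularization. *SIAM J. Optim.* **29**.

Chizat, L. (2022). Sparse optimization on measures with over-parameterized gradient descent. *Math. Program.* **194**.

Chizat, L. and Bach, F. (2018). On the global convergence of gradient descent for over-parameterized models using optimal transport. *NeurIPS*.

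Chizat, L. and Bach, F. (2020). Implicit bias of gradient descent for wide two-layer neural networks trained with the logistic loss. *COLT*.

Drusvyatskiy, D., Ioffe, A. D. and Lewis, A. S. (2016). Generic minimizing behavior in semialgebraic optimization. *SIAM J. Optim.* **26**.

Guillemin, V. and Pollack, A. (1974). *Differential Topology*. Prentice-Hall.

Hu, K., Ren, Z., Šiška, D. and Szpruch, Ł. (2021). Mean-field Langevin dynamics and energy landscape of neural networks. *Ann. Inst. H. Poincaré Probab. Statist.* **57**.

Ji, Z. and Telgarsky, M. (2020). Directional convergence and alignment in deep learning. *NeurIPS*.

Kurdyka, K. (1998). On gradients of functions definable in o-minimal structures. *Ann. Inst. Fourier* **48**.

Lee, J. D., Panageas, I., Piliouras, G., Simchowitz, M., Jordan, M. I. and Recht, B. (2019). First-order methods almost always avoid strict saddle points. *Math. Program.* **176**.

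Lindsay, B. G. (1983). The geometry of mixture likelihoods: a general theory. *Ann. Statist.* **11**.

Lyu, K. and Li, J. (2020). Gradient descent maximizes the margin of homogeneous neural networks. *ICLR*.

Mei, S., Montanari, A. and Nguyen, P.-M. (2018). A mean field view of the landscape of two-layer neural networks. *Proc. Natl. Acad. Sci.* **115**.

Muşat, A.-A. and Boumal, N. (2025). Gradient descent avoids strict saddles with a simple line-search method too. arXiv:2507.13804.

Nitanda, A., Wu, D. and Suzuki, T. (2022). Convex analysis of the mean field Langevin dynamics. *AISTATS*.

Rajaratnam, B., Roberts, S., Sparks, D. and Dalal, O. (2016). Lasso regression: estimation and shrinkage via the limit of Gibbs sampling. *J. R. Stat. Soc. B* **78**. arXiv:1401.2480.

Rotskoff, G., Jelassi, S., Bruna, J. and Vanden-Eijnden, E. (2019). Neuron birth-death dynamics accelerates gradient descent and converges asymptotically. *ICML*.

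van den Dries, L. (1998). *Tame Topology and O-minimal Structures*. Cambridge University Press.

van den Dries, L. and Miller, C. (1994). On the real exponential field with restricted analytic functions. *Israel J. Math.* **85**.

Wei, C., Lee, J. D., Liu, Q. and Ma, T. (2019). Regularization matters: generalization and optimization of neural nets v.s. their induced kernel. *NeurIPS*.

Wojtowytsch, S. (2020). On the convergence of gradient descent training for two-layer ReLU-networks in the mean field regime. arXiv:2005.13530.

Yan, Y., Wang, K. and Rigollet, P. (2024). Learning Gaussian mixtures using the Wasserstein–Fisher–Rao gradient flow. *Ann. Statist.* **52**.

# Supplemental Section

## A Proofs

**Proof of Lemma 1.** Fix $L\ge F(\nu_0)$ and a compact set $K\subset O$ containing a neighborhood of $h(K_L)$. Given a continuous curve $\eta:[0,T]\to K$, solve the two differential equations in (3) with $V_t$ replaced by $\lambda+\langle\nabla R(\eta_t),\phi\rangle$.

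The vector field is tangent to the compact manifold $\Theta$, continuous in time, and Lipschitz in space. Hence the solution $X^\eta_t$ exists and is a homeomorphism. The weight $\omega_t^\eta$ is the exponential of a continuous function. Since $\nabla R$ is Lipschitz on $K$, Gronwall's inequality gives, for two curves $\eta$ and $\zeta$ and all $t\le T$,

$$\sup_\Theta\big(\|X_t^\eta-X_t^\zeta\|+|\omega_t^\eta-\omega_t^\zeta|\big)\le C_T\int_0^t\|\eta_{t'}-\zeta_{t'}\|\,dt'. \tag{9}$$

Solutions of (3) correspond to fixed points of the map $\eta\mapsto\big(\int\phi(X^\eta_t)\,\omega_t^\eta\,d\nu_0\big)_{t\le T}$. For $T$ small, depending only on $L$, this map preserves the set of curves in $K$, and by (9) it is a contraction.

Differentiating $\int g(X_t)\omega_t\,d\nu_0$ gives the first identity in (4). The second follows from the chain rule, on taking $g=V_t$ with its time argument frozen. Thus $\nu_T\in K_L$, and the construction can be repeated indefinitely. This proves (i) and (ii). If instead $\nabla R$ is bounded and Lipschitz, take $K=\mathbb R^n$ and use $|\nu_t|\le e^{Ct}|\nu_0|$ to continue the solution.

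For (iii), let $\nu_0'\to\nu_0$ weakly. Eventually both flows lie in $K_L$ with $L=F(\nu_0)+1$. By (9), for $t\le T$,

$$\|h(\nu_t')-h(\nu_t)\|\le\Big\|\int\phi(X_t)\,\omega_t\,d(\nu_0'-\nu_0)\Big\|+C\int_0^t\|h(\nu'_{t'})-h(\nu_{t'})\|\,dt' .$$

The functions $\phi(X_t)\omega_t$, $t\le T$, form a compact family in $C(\Theta;\mathbb R^n)$. The first term therefore tends to zero uniformly in $t$. Gronwall's inequality gives uniform convergence of the fits, and (9) then gives $|\nu_T'|\to|\nu_T|$. Hence $F(\nu'_T)\to F(\nu_T)$. ∎

**Proof of Lemma 6.** There exist levels $\min V<\ell_1<\ell_2$, with $\ell_2$ arbitrarily close to $\min V$, such that the band $\{\ell_1\le V\le\ell_2\}$ contains no critical point of $V$. In the tame case, this follows from Kurdyka's inequality applied to $V\circ\pi-\min V$ on the set where it is positive. In the smooth case, it follows from Sard's theorem and the compactness of the set of critical values. By compactness, $\|\nabla V\|\ge\kappa>0$ on the band.

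Fix $0<\varepsilon\le\kappa$. By hypothesis, the set

$$J=\{t:\|V_t-V\|_\infty+\|\nabla V_t-\nabla V\|_\infty>\varepsilon\}$$

has finite measure. Along any particle,

$$\frac d{dt}V(X_t)=-\beta(X_t)\,\big\langle\nabla V(X_t),\nabla V_t(X_t)\big\rangle .$$

This derivative is always at most some constant $C$. It is nonpositive when $X_t$ is in the band and $t\notin J$, because the inner product is then at least $\|\nabla V\|(\|\nabla V\|-\varepsilon)\ge0$.

Choose $T$ so that $C$ times the measure of $J\cap[T,\infty)$ is less than $\ell_2-\ell_1$. After time $T$, no particle can cross the band from $\ell_1$ to $\ell_2$.

Let $A=\{\theta:V(X_T(\theta))<\ell_1\}$. This set is open, and it is nonempty because $X_T$ is onto. Thus $\nu_0(A)>0$. For $\theta\in A$ and $t\ge T$ we have $V(X_t(\theta))<\ell_2$, and so $V_t(X_t(\theta))\le\ell_2+\varepsilon$ whenever $t\notin J$. Since $V_t$ is uniformly bounded and $J$ has finite measure, there is a constant $C'$ with

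$$|\nu_t|\ge\int_A\omega_t\,d\nu_0\ge e^{-\alpha(\ell_2+\varepsilon)(t-T)-C'}\int_A\omega_T\,d\nu_0 .$$

The last integral is positive. Take logarithms, divide by $t$, and let $t\to\infty$. Then let $\varepsilon\downarrow0$ and $\ell_2\downarrow\min V$. ∎

**Proof of Theorem 7.** The flow stays in $K_L$ with $L=F(\nu_0)$, and $F(\nu_t)$ decreases to a limit $c$. Put $\Delta_t=F(\nu_t)-c$.

*Part (i).* If $\Delta_t$ reaches zero, then $D(\nu_t)=0$ from that time on, and the integral is finite. Otherwise, take $\rho$ and $\psi$ from Lemma 5, and choose $T$ with $\Delta_T<\rho$. For $t\ge T$, (4) and (7) give

$$-\frac d{dt}\psi(\Delta_t)=\psi'(\Delta_t)\,D(\nu_t)\ge\sqrt{D(\nu_t)} .$$

Hence $\int_T^\infty\sqrt{D(\nu_t)}\,dt\le\psi(\Delta_T)<\infty$.

For $g\in C^1(\Theta)$, (4) and the Cauchy–Schwarz inequality yield

$$\Big|\frac d{dt}\int g\,d\nu_t\Big|\le\sqrt{D(\nu_t)}\,\Big(\int(\alpha g^2+\beta\|\nabla g\|^2)\,d\nu_t\Big)^{1/2}.$$

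The last factor is bounded, since the mass is bounded. So $\int g\,d\nu_t$ converges. As $K_L$ is compact and $C^1(\Theta)$ is dense in $C(\Theta)$, the measures $\nu_t$ converge weakly to some $\nu_\infty\in K_L$. By continuity, $F(\nu_\infty)=c$ and $D(\nu_t)\to D(\nu_\infty)$. Integrability of $\sqrt{D(\nu_t)}$ forces $D(\nu_\infty)=0$.

*Part (ii).* We may assume $\Delta_t>0$ for all $t$. Concavity and $\psi(0)=0$ give $\Delta_t\psi'(\Delta_t)\le\psi(\Delta_t)$. For $t\ge T$,

$$\frac d{dt}\frac1{\Delta_t}=\frac{D(\nu_t)}{\Delta_t^2}\ge\frac1{\big(\Delta_t\psi'(\Delta_t)\big)^2}\ge\frac1{\psi(\Delta_t)^2}.$$

The right side tends to infinity. Hence $1/(t\Delta_t)\to\infty$.

*Part (iii).* By (i), $\nabla R(h(\nu_t))$ converges to $u=\nabla R(h(\nu_\infty))$. Lemma 6 therefore applies with $V=V_{\nu_\infty}$. If $\min V<0$, the mass would grow exponentially, which is impossible in $K_L$. Thus $V_{\nu_\infty}\ge0$, and Lemma 4 shows that $\nu_\infty$ is a global minimizer. ∎

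**Proof of Lemma 10.** Apply Carathéodory's theorem to $\phi(\operatorname{supp}\nu)$. Any stationary triple can be replaced, keeping $p$ and $\gamma$, by one with $\nu=\sum_{j=1}^{n+1}a_j\delta_{\theta_j}$, where the two equalities in (8) hold at every $\theta_j$. Thus $\mathcal N$ is described by a first-order formula in finitely many real variables, and it is tame.

We use three standard facts (van den Dries, 1998, Chapters 6 and 7). A tame set of positive measure has interior. A tame family of nonempty sets has a tame selection. A tame map on an open set is $C^1$ on a dense open subset.

Suppose that $\mathcal N$ is not null. Then, on some open ball of values of $s$, there are two $C^1$ families of atomic stationary triples, with a common value $\gamma(s)$ and with different vectors $p$ at every $s$.

Consider one family $(a_j(s),\theta_j(s),p(s),\gamma(s))$ and a point $s^0$ of the ball. Put $p^0=p(s^0)$ and $k_i(s)=\sum_ja_j(s)\phi_i(\theta_j(s))$. By (8), the function

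$$s\longmapsto\sum_ip_i^0\,s_i\,k_i(s)-\gamma(s)$$

is nonnegative and vanishes at $s^0$. Its gradient at $s^0$ is therefore zero.

Let $U=\langle p^0,\phi^{s^0}\rangle$. Differentiating the factors $k_i$ with respect to $s_l$ contributes

$$\sum_j(\partial_la_j)\,U(\theta_j)+\sum_ja_j\langle\nabla U(\theta_j),\partial_l\theta_j\rangle .$$

This is zero, since $U(\theta_j)=\gamma$, $\sum_ja_j=1$ and $\nabla U(\theta_j)=0$. Hence $\partial_l\gamma(s^0)=p_l^0k_l(s^0)$.

The vanishing of the displayed function at $s^0$, together with the inequalities in (8), also gives $p_l^0s_l^0k_l(s^0)=p_l^0\gamma(s^0)$. Therefore

$$p_l^0=s_l^0\,\partial_l\gamma(s^0)/\gamma(s^0).$$

So $p$ is determined by the function $\gamma(\cdot)$. The two families must have the same $p$, a contradiction. ∎

**Proof of Theorem 11.** Write $\phi$ for $\phi^s$. Put

$$M=|\nu_t|,\qquad\bar\nu_t=\nu_t/M,\qquad S=-R(h(\nu_t)),\qquad p_t=-\nabla R(h(\nu_t)).$$

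Then $p_t$ is a probability vector and $V_t=-U_t$, where $U_t=\langle p_t,\phi\rangle$. Define

$$\bar U_t=\int U_t\,d\bar\nu_t,\qquad E_t=\int\big(\alpha(U_t-\bar U_t)^2+\beta\|\nabla U_t\|^2\big)d\bar\nu_t,\qquad\gamma_t=S/M .$$

Since $h_i(\nu_t)=S-\log p_{t,i}$, and the entropy of $p_t$ is at most $\log n$,

$$\gamma_t\le\min_ih_i(\bar\nu_t)\le\bar U_t\le\gamma_t+(\log n)/M. \tag{10}$$

By (4), $\dot M=\alpha M\bar U_t$ and $\dot S=M(\alpha\bar U_t^2+E_t)$. Consequently,

$$\dot\gamma_t=E_t+\alpha\bar U_t(\bar U_t-\gamma_t).$$

By hypothesis, $S>0$ from some time on. From then on $\bar U_t\ge\gamma_t>0$, and so $\dot\gamma_t\ge E_t\ge0$. This is the margin monotonicity of Lyu and Li (2020). Since $\gamma_t\le\gamma^\star$, we conclude that $\gamma_t$ increases to some $\gamma\in(0,\gamma^\star]$ and that $\int_0^\infty E_t\,dt<\infty$.

The equation for $M$ now shows that $M\to\infty$. By (10), both $\min_ih_i(\bar\nu_t)$ and $\bar U_t$ tend to $\gamma$. Hence

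$$t^{-1}\log M\to\alpha\gamma. \tag{11}$$

There are times $t_k\to\infty$ with $E_{t_k}\to0$. Along any such sequence, every limit point of $(\bar\nu_{t_k},p_{t_k})$ forms a stationary triple with value $\gamma$. As $s\notin\mathcal N$, all these limit points have the same vector $p_\infty$.

By compactness, for each $\varepsilon>0$ the quantity $E_t$ is bounded away from zero at all large times with $\|p_t-p_\infty\|>\varepsilon$. These times have finite measure. Lemma 6, with $\lambda=0$ and $u=-p_\infty$, and (11) give

$$\gamma\ge\max_\Theta\langle p_\infty,\phi\rangle .$$

If $\nu^\star$ is a probability measure attaining $\gamma^\star$, the right side is at least $\langle p_\infty,h(\nu^\star)\rangle\ge\gamma^\star$. Therefore $\gamma=\gamma^\star$. ∎
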